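\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[letterpaper, left=2.5cm, right=2.5cm, top=2.5cm, bottom=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title{Strong acyclic colorings of digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A digraph is \emph{strongly $k$-colorable} if, for every partition of its vertices into parts of size at most $k$, it has a $k$-coloring with no monochromatic directed cycle and no color repeated within a part. We prove that a digraph of maximum out-degree $d$ is strongly $(q-1)$-colorable for every prime power $q>2d$, whatever its in-degrees are. This establishes the strong acyclic coloring conjecture of Aharoni, Berger, and Kfir when $2d+1$ is a prime power, and asymptotically for all $d$. The result is derived from a theorem on the homology of the complex of partial acyclic list colorings. We also solve the corresponding problem for a single color class. In digraphs with out-degrees at most $d$ and no directed cycle shorter than $g$, the least part size that guarantees an acyclic transversal is exactly $\lceil gd/(g-1)\rceil$.
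\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a finite digraph without loops or parallel arcs. Two opposite arcs are allowed and form a cycle of length two. We write $d^{+}(v)$ for the out-degree of a vertex $v$. A set of vertices is \emph{acyclic} if it spans no directed cycle, and a coloring is acyclic if all its color classes are. Suppose that the vertices of $D$ are divided into parts. A \emph{transversal} is a set with exactly one vertex in each part. We call $D$ \emph{strongly $k$-colorable} if, whenever all parts have size at most $k$, there is an acyclic $k$-coloring in which vertices of the same part get distinct colors.

If the edges of a graph are replaced by pairs of opposite arcs, then acyclic sets become independent sets, and we recover the strong colorings of Alon \cite{Alon} and Fellows \cite{Fellows}. For graphs of maximum degree $\Delta$, Haxell \cite{Haxell01} showed that parts of size $2\Delta$ always have an independent transversal, and Szab\'{o} and Tardos \cite{ST} showed that $2\Delta-1$ is not enough. The Strong Coloring Conjecture predicts that these graphs are strongly $2\Delta$-colorable. Haxell proved the bounds $3\Delta-1$ and $(11/4+o(1))\Delta$ in \cite{Haxell04,Haxell08}, and Aharoni, Berger, and Ziv \cite{ABZ} confirmed the fractional version.

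Aharoni, Berger, and Kfir \cite{ABK} carried these questions over to digraphs. They obtained acyclic transversals from bounds on the connectivity of the complex of acyclic sets, posed a strong acyclic coloring conjecture, and proved a fractional version of it. In the form considered here, the conjecture says that every digraph with out-degrees at most $d\geq 1$ is strongly $2d$-colorable. The recoloring argument of \cite{ABZ} adapts to digraphs, but it needs $3d$ colors. We prove the conjecture for every $d$ such that $2d+1$ is a prime power. For the remaining values of $d$ we do not reach the exact bound, but we show that $(2+o(1))d$ colors suffice. These statements contain their undirected counterparts. They also apply to digraphs with unbounded in-degrees, where the forbidden configurations are cycles of arbitrary length.

A more basic problem arising from \cite{ABK} is to find the part size that forces one acyclic transversal. The examples of \cite{ST} are full of cycles of length two, so one expects a smaller answer when short cycles are excluded. We determine it for all values of the out-degree and the girth. For oriented graphs it is $\lceil 3d/2\rceil$.

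The proofs are topological. We remove constraints one at a time and compare the resulting complexes by exact sequences, as Meshulam \cite{Meshulam03} did for independence complexes. In one step a vertex is deleted while holding two colors, and each in-neighbor pays for both. This accounting was used for majority colorings by Anholcer, Bosek, and Grytczuk \cite{ABG}. Complexes of partial proper colorings of graphs were studied by Engstr\"{o}m \cite{Engstrom}, who obtained optimal connectivity with a number of colors quadratic in $\Delta$, and by Engstr\"{o}m and Nor\'{e}n \cite{EN}. To pass from connectivity to strong colorings we use parts of size $q-1$ and one extra vertex, a configuration taken from the colored Tverberg theorem of Blagojevi\'{c}, Matschke, and Ziegler \cite{BMZ}.

\section{The results}

We need some notation for homology, which is taken over an arbitrary fixed field. A \emph{complex} is a finite family of finite sets closed under taking subsets. If $M\subseteq K$ are complexes, then $F=K\setminus M$ is a basis of the relative augmented chain complex. We grade this chain complex by cardinality rather than dimension. Let $\eta(F)$ be the least grade in which its homology is non-zero, with $\eta(F)=\infty$ if there is none. Thus, for a non-empty complex $K$, the inequality $\eta(K)\geq h$ means that $\widetilde H_i(K)=0$ for all $i\leq h-2$. A cone has $\eta=\infty$.

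The following facts are standard. The first two come from the long exact sequence of homology, and the third is a shift of the grading.
\begin{enumerate}
\item[(A)] Let $F$ be split into families $F_1,\dots,F_r$ so that no member of $F_j$ is contained in a member of $F_i$ for $i<j$. Then $\eta(F)\geq\min_j\eta(F_j)$.
\item[(B)] If $M\subseteq K$ are complexes, then $\eta(M)\geq\min\{\eta(K),\,\eta(K\setminus M)-1\}$.
\item[(C)] If a set $C$ is disjoint from all members of a complex $K$, then $\eta(\{C\cup\tau:\tau\in K\})=|C|+\eta(K)$.
\end{enumerate}

Suppose that each vertex $v$ of a digraph has a finite list of colors $L(v)$. For a set $\rho$ of pairs $(v,a)$ with $a\in L(v)$, put $\rho_a=\{v:(v,a)\in\rho\}$. We call $\rho$ a \emph{partial acyclic coloring} if it gives each vertex at most one color and every class $\rho_a$ is acyclic. These sets form a complex, which is the subject of our main theorem.

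\begin{theorem}\label{main}
Let $D$ be a digraph on $n$ vertices, with lists satisfying $|L(v)|\geq 2d^{+}(v)+1$ for every vertex $v$. Then the complex $K$ of partial acyclic colorings satisfies $\eta(K)\geq n$.
\end{theorem}

\begin{proof}
We strengthen the statement in two ways. First, each color $a$ comes with its own spanning subdigraph $D_a$ of $D$, and the class $\rho_a$ has to be acyclic only in $D_a$. Arcs, paths, and cycles of $D_a[\rho_a]$ are called \emph{monochromatic}. Second, there is a \emph{special} vertex $y$ whose in-neighbors may be one color short:
\begin{equation}\label{budget}\tag{$\ast$}
|L(v)|\geq
\begin{cases}
2d^{+}(v) & \text{if $vy$ is an arc of $D$,}\\
2d^{+}(v)+1 & \text{otherwise.}
\end{cases}
\end{equation}
Out-degrees are measured in $D$. We use induction on $n$ and, for fixed $n$, on the total number of arcs in the digraphs $D_a$. For $n=0$ there is nothing to prove. Let $n\geq 1$. Since $D$ has no loops, the list $L(y)$ is non-empty. Fix a color $c\in L(y)$.

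Suppose first that $D_c$ has no arc $wy$ with $c\in L(w)$. Let $F_1$ consist of those members of $K$ that give $y$ a color other than $c$. Then $K\setminus F_1$ is a cone with apex $(y,c)$. By (A), it is enough to show that
\begin{equation}\label{one}\tag{1}
\eta(F_1)\geq n.
\end{equation}

Suppose next that $D_c$ has an arc $wy$ with $c\in L(w)$. Define $K^{+}\supseteq K$ in the same way as $K$, except that $w$ may now carry the color $c$ together with one other color. Let $M\supseteq K$ and $M^{+}\supseteq K^{+}$ be the corresponding complexes after the arc $wy$ is removed from $D_c$. Put $F_2=K^{+}\setminus K$ and $F_3=M^{+}\setminus K^{+}$. The members of $F_2$ give two colors to $w$. Each member of $F_3$ has a cycle of color $c$ through the arc $wy$. We shall show that
\begin{equation}\label{two}\tag{2}
\eta(F_2)\geq n+1\qquad\text{and}\qquad\eta(F_3)\geq n+1.
\end{equation}
The argument for $F_2$ will not use the presence of $wy$ in $D_c$, so it also gives $\eta(M^{+}\setminus M)\geq n+1$. These bounds suffice. We have $\eta(M)\geq n$ by induction, and hence $\eta(M^{+})\geq n$ by (A). Applying (B) twice, we get $\eta(K^{+})\geq n$ and then $\eta(K)\geq n$.

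It remains to prove (\ref{one}) and (\ref{two}). Let $F$ be one of the three families. Its \emph{root} $x$ is the vertex $y$ for $F_1$ and $F_3$, and the vertex $w$ for $F_2$. The \emph{core} of $\rho\in F$ is the set of pairs $(u,a)\in\rho$ such that $D_a[\rho_a]$ has a directed path, possibly of length zero, from $u$ to $x$. The core contains all pairs of $\rho$ at the root and all monochromatic cycles through the root, so it is itself a member of $F$. If $\rho'\subseteq\rho$, then the core of $\rho'$ is contained in the core of $\rho$. We may therefore split $F$ according to the core, list the cores in order of size, and apply (A). This reduces the task to bounding $\eta(F^C)$, where $F^C$ is the family of members of $F$ with a given core $C$.

Let $U$ be the set of vertices colored by $C$, except that in the case of $F_3$ we leave $w$ out of $U$. The root belongs to $U$, and
\[
|C|=|U|\quad\text{for }F_1,\qquad\qquad |C|=|U|+1\quad\text{for }F_2\text{ and }F_3.
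\]
For $u\notin U$, form $L^C(u)$ by deleting from $L(u)$ every color $a$ such that $D_a$ has an arc from $u$ to $C_a$. In the case of $F_3$ this deletes $c$ from the list of $w$. Let $K^C$ be the complex of partial acyclic colorings for the digraphs $D_a-U$ and the lists $L^C$. We claim that
\begin{equation}\label{three}\tag{3}
F^C=\{C\cup\tau:\tau\in K^C\}.
\end{equation}

Let $\rho\in F^C$ and $\tau=\rho\setminus C$. Then $\tau$ colors no vertex of $U$ and gives every other vertex at most one color. It has no monochromatic cycle, since any such cycle of $\rho$ passes through the root. No monochromatic arc leads from $\tau$ to $C$, because its tail would belong to the core. Hence $\tau\in K^C$. Conversely, let $\tau\in K^C$. By the choice of lists, no monochromatic arc of $C\cup\tau$ leads from $\tau$ to $C$. So $C\cup\tau$ has the same monochromatic cycles as $C$, and the same monochromatic paths to the root. The only vertex that can be colored by both $C$ and $\tau$ is $w$ in the case of $F_3$, where this is permitted. Thus $C\cup\tau\in F^C$, which proves (\ref{three}).

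We now verify that $D-U$, with the lists $L^C$, satisfies (\ref{budget}) for some special vertex, unless it has no vertices at all. Let $u\notin U$ have $t$ out-neighbors in $U$. Say that $u$ is \emph{safe} if
\[
|L^C(u)|\geq 2(d^{+}(u)-t)+1.
\]
Every vertex that is not safe must be an in-neighbor of the new special vertex and lack only one color.

For $F_1$, the core uses one color and $y\in U$. If $t=0$, then $u$ loses no color and is not an in-neighbor of $y$, so it is safe. If $t\geq 1$, then $|L^C(u)|\geq 2d^{+}(u)-1$, and $u$ is safe again. Any remaining vertex can be made special.

For $F_3$, the core also uses one color and $y\in U$. As before, $u$ is safe if $t\geq1$, and this includes $u=w$. If $t=0$, then $u$ is not an in-neighbor of $y$, and it can lose the color $c$ only if $uw$ is an arc. So (\ref{budget}) holds with $w$ as the special vertex.

For $F_2$, the core uses two colors. Hence $u$ loses at most two colors, and none if $t=0$. If $y\notin U$, then (\ref{budget}) continues to hold with the special vertex $y$. Let $y\in U$. A vertex that is not an in-neighbor of $y$ is safe by the same count. Let $u$ be an in-neighbor of $y$. If $t=1$, then $u$ loses at most one color, because $y$ carries only one, and so $|L^C(u)|\geq 2d^{+}(u)-1$. If $t\geq 2$, then $|L^C(u)|\geq 2d^{+}(u)-2$. In both situations $u$ is safe, and any remaining vertex can be made special.

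Since $U$ is non-empty, induction gives $\eta(K^C)\geq n-|U|$. By (\ref{three}) and (C),
\[
\eta(F^C)\geq |C|+n-|U|.
\]
The right-hand side is $n$ for $F_1$, and $n+1$ for $F_2$ and $F_3$. This proves (\ref{one}) and (\ref{two}), and with them the theorem.
\end{proof}

To obtain strong colorings we use the following lemma of Volovikov \cite{Volovikov}. \emph{Let $p$ be a prime, and let the group $\Gamma=\mathbb{Z}_p^{r}$ act on a finite simplicial complex $X$ and on a sphere $S^{N}$, in both cases with no point fixed by the whole group. If $\widetilde H_i(X;\mathbb{F}_p)=0$ for all $i\leq N$, then there is no continuous $\Gamma$-equivariant map from $X$ to $S^{N}$.}

\begin{corollary}\label{strong}
Let $d\geq1$, and let $q>2d$ be a prime power. Every digraph with out-degrees at most $d$ is strongly $k$-colorable for all $k\geq q-1$.
\end{corollary}

\begin{proof}
Let $V_1,\dots,V_m$ be the parts. After adding isolated vertices we may assume that each has exactly $k$ elements.

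Consider first $k=q-1$, where $q=p^r$. Add one more isolated vertex $z$, which belongs to no part, and give every vertex the list $\Gamma=\mathbb{Z}_p^r$. Put $N=m(q-1)-1$. There are $N+2$ vertices, so by Theorem \ref{main} the complex $K$ of partial acyclic colorings has $\widetilde H_i(K;\mathbb{F}_p)=0$ for $i\leq N$. The group $\Gamma$ acts freely on $K$ by translating the colors.

Let $W$ be the space of vectors in $\mathbb{R}^{\Gamma}$ with coordinate sum zero. For $a\in\Gamma$, let $e_a$ be the orthogonal projection onto $W$ of the corresponding basis vector. A combination $\sum_a\lambda_ae_a$ vanishes exactly when all $\lambda_a$ are equal. The group $\Gamma$ acts on $W^m$ by permuting coordinates, and it fixes no point of the unit sphere, which has dimension $N$.

Define a map $f$ from $K$ to $W^m$ as follows. For $v\in V_i$, the pair $(v,a)$ goes to the vector with $e_a$ in position $i$ and zeros elsewhere. The pair $(z,a)$ goes to $(e_a,\dots,e_a)$. Extend $f$ affinely to all faces. This map is equivariant, so by Volovikov's lemma it has a zero. In other words, there is a non-empty partial acyclic coloring, with positive weights on the colored vertices, such that in each set $V_i\cup\{z\}$ all $q$ colors have the same total weight.

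One of these sets contains a colored vertex, and therefore contains all $q$ colors. It has only $q$ elements, so $z$ is colored. Consequently every set $V_i\cup\{z\}$ contains all $q$ colors. Thus each part is completely colored, with the $q-1$ colors different from that of $z$, as required.

For $k>q-1$ we use induction on $k$. Select $q-1$ vertices from each part. By the case just proved, the selected sets have an acyclic transversal. Give it a color of its own, and color the remaining vertices with $k-1$ other colors.
\end{proof}

\begin{corollary}\label{conj}
Every digraph with out-degrees at most $d$ is strongly $2d$-colorable if $2d+1$ is a prime power. For arbitrary $d\geq 1$, it is strongly colorable with $2d+O(d^{0.525})$ colors.
\end{corollary}

\begin{proof}
For the first assertion take $q=2d+1$. For the second, use the theorem of Baker, Harman, and Pintz \cite{BHP} that the interval $[x-x^{0.525},x]$ contains a prime for all large $x$.
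\end{proof}

We turn to single transversals. The case $g=2$ of the next theorem shows that the number $2d$ in Corollary \ref{conj} cannot be lowered. We use the topological Hall theorem of Aharoni and Haxell \cite{AH}, in Meshulam's homological form \cite{Meshulam01}, with rational coefficients. \emph{Let the vertices of a complex $K$ be divided into parts. If, for every $j$, the subcomplex induced on the union of any $j$ parts has $\eta\geq j$, then $K$ contains a transversal.}

\begin{theorem}\label{girth}
Let $d\geq1$ and $g\geq2$. Let $D$ be a digraph with out-degrees at most $d$ and no directed cycle of length less than $g$. If its vertices are divided into parts of size at least $gd/(g-1)$, then there is an acyclic transversal. For all $d$ and $g$, this fails for parts of size $\lceil gd/(g-1)\rceil-1$.
\end{theorem}

\begin{proof}
Let $A(D)$ be the complex of acyclic sets of $D$. The assumptions on $D$ pass to induced subdigraphs. So, by the topological Hall theorem, it is enough to show that every such digraph on $n$ vertices satisfies
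\begin{equation}\label{four}\tag{4}
\eta(A(D))\geq\frac{(g-1)n}{gd}.
\end{equation}

We use induction on $n$, the case $n=0$ being trivial. Choose a vertex $x$, and let $A^{+}$ consist of the sets $\sigma$ for which $\sigma\setminus\{x\}$ is acyclic. This is a cone containing $A(D)$. Every member $\sigma$ of $F=A^{+}\setminus A(D)$ spans a cycle through $x$. This time, let the core of $\sigma$ be the set of vertices reachable \emph{from} $x$ in $D[\sigma]$.

Let $C$ be a core, and let $N^{+}(C)$ be the set of all out-neighbors of vertices of $C$. The core contains a cycle through $x$, so $|C|\geq g$ and $C\subseteq N^{+}(C)$. If $C\cup\tau$ has core $C$, where $\tau$ is disjoint from $C$, then $\tau$ is acyclic and avoids $N^{+}(C)$. Conversely, for any acyclic set $\tau$ avoiding $N^{+}(C)$, no arc leads from $C$ to $\tau$. Then all cycles of $C\cup\tau$ lie in $C$, and $C\cup\tau$ is a member of $F$ with core $C$. Hence the members of $F$ with core $C$ form the family
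\[
F^C=\{C\cup\tau:\tau\in A(D-N^{+}(C))\}.
\]
As $|N^{+}(C)|\leq d|C|$, induction and (C) give
\[
\eta(F^C)\geq |C|+\frac{(g-1)(n-d|C|)}{gd}=\frac{(g-1)n}{gd}+\frac{|C|}{g}\geq\frac{(g-1)n}{gd}+1.
\]
Cores are again monotone under inclusion, so by (A) the same bound holds for $\eta(F)$. Now (\ref{four}) follows from (B).

For the second assertion put $b=\lceil gd/(g-1)\rceil-1$. Then $b\geq d$ and $(g-1)(b-d)\leq d-1$. We redistribute parts as Haxell and Wdowinski \cite{HW} did for graphs. Let $B$ consist of disjoint sets $X_1,\dots,X_g$ of size $d$, with all arcs from $X_j$ to $X_{j+1}$, indices taken modulo $g$. Its out-degrees equal $d$, and its shortest cycles have length $g$. With the sets $X_j$ as parts, it has no acyclic transversal.

Suppose that a disjoint union of copies of $B$ is divided into parts of size at least $d$, with no acyclic transversal, and that some part $Y$ has fewer than $b$ vertices. Split $Y$ into sets $Y_1,\dots,Y_g$, the first $g-1$ of which have size $b-d$. Add a new copy of $B$, and replace the part $Y$ by the $g$ parts $X_j\cup Y_j$. A transversal that meets $Y$ contains a transversal of the old partition. A transversal that avoids $Y$ meets every $X_j$. In both cases it spans a cycle.

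The first $g-1$ new parts have size $b$, and the last one has size
\[
d+|Y|-(g-1)(b-d)\geq|Y|+1.
\]
So the total amount by which the parts fall short of $b$ has decreased. After finitely many steps all parts have at least $b$ vertices, and we delete the surplus.
\end{proof}

\section{Discussion}

Reversing all arcs preserves acyclic sets, so every result above also holds with in-degrees in place of out-degrees. For independent sets, a bound on only one of the two degrees would be useless. To see this, take a part with $k$ vertices, and for each of them a further part of size $k$ whose vertices all point to it. The out-degrees are at most one, yet there is no independent transversal, however large $k$ is.

The list size in Theorem \ref{main} cannot be reduced to $2d^{+}(v)$. For a cycle of length two with two colors, the complex consists of two disjoint edges. The theorem itself involves no arithmetic condition. Prime powers enter only through Volovikov's lemma, so this is the step that would have to be replaced to obtain the bound $2d$ for every $d$. The first value left open by Corollary \ref{conj} is $d=7$, where we get $15$ colors instead of $14$.

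The girth plays no role in our proof of Theorem \ref{main}, whereas Theorem \ref{girth} shows that it changes the threshold for a single transversal. For general digraphs, the thresholds for one acyclic transversal and for a partition into acyclic transversals agree whenever $2d+1$ is a prime power. We expect the two thresholds to agree for oriented graphs as well.

\begin{conjecture}
Every oriented graph with out-degrees at most $d\geq 1$ is strongly $\lceil 3d/2\rceil$-colorable.
\end{conjecture}

\end{document}
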